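\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\mfc}{\mathfrak{c}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\wh}{\widehat}

\begin{document}

\title[C*-superrigidity of $ax+b$-groups]{C*-superrigidity of Baumslag--Solitar groups and of $ax+b$-groups attached to number fields}
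\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the solvable Baumslag--Solitar groups $\BS(1,n)$, $|n|\geq 2$, are determined among all discrete groups by their reduced C*-algebras. The same holds for $\Z[\Gamma]\rtimes\Gamma$ whenever $\Gamma$ is a finitely generated torsion-free group of algebraic numbers, no Galois conjugate of $\Gamma$ lies on the unit circle, and $\Z[\Gamma]$ is a principal ideal domain. Without the last condition, the C*-algebra still determines the number field $\Q(\Gamma)$, and it determines the group up to finitely many possibilities.
\end{abstract}

\maketitle

\setlength{\parindent}{0pt}\setlength{\parskip}{0.3cm}

\section{Introduction}

A discrete group $G$ acts on $\ell^2(G)$ by left translations, and these operators generate the reduced group C*-algebra $C^*_r(G)$. One calls $G$ \emph{C*-superrigid} if every discrete group $H$ with $C^*_r(H)\cong C^*_r(G)$ is isomorphic to $G$. Nothing is assumed about $H$, and the isomorphism need not respect any further structure. The problem of deciding which torsion-free groups have this property was highlighted in \cite{I-P-V}. For amenable groups, the positive answers in the literature concern, to our knowledge, only virtually nilpotent groups.

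The simplest amenable groups of exponential growth are the solvable Baumslag--Solitar groups
\[
 \BS(1,n)=\langle a,t \mid tat^{-1}=a^n\rangle\cong \Z[1/n]\rtimes\Z,\qquad |n|\geq 2 .
\]
They belong to a family of $ax+b$-groups attached to number fields. Let $K$ be a number field. We call a subgroup $\Gamma\subseteq K^\times$ \emph{admissible} if it is finitely generated and torsion-free, if $K=\Q(\Gamma)$, and if no embedding $K\to\C$ maps $\Gamma$ into the unit circle. The last condition is automatic if $\Gamma$ is non-trivial and $K$ is totally real. Let $R=\Z[\Gamma]$ be the subring of $K$ generated by $\Gamma$. Every non-zero ideal $\mfa$ of $R$ gives a finitely generated torsion-free metabelian group $\mfa\rtimes\Gamma$.

Are these groups C*-superrigid? For the Baumslag--Solitar groups we obtain a complete answer.

\begin{theorem}\label{BS}
The group $\BS(1,n)$ is C*-superrigid for every integer $n$ with $|n|\geq 2$.
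\end{theorem}

This is the case $K=\Q$, $\Gamma=\langle n\rangle$ of our main result.

\begin{theorem}\label{main}
Let $\Gamma\subseteq K^\times$ be admissible. If $R=\Z[\Gamma]$ is a principal ideal domain, then $R\rtimes\Gamma$ is C*-superrigid.
\end{theorem}

The theorem applies to every non-trivial finitely generated torsion-free subgroup of $\Q^\times$, and so to the group $\Z[1/6]\rtimes\Z^2$ of Furstenberg's $\times 2,\times 3$ problem. It applies to the fundamental group of the torus bundle with monodromy $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, which is a lattice in $\mathrm{Sol}$. There are examples in every number field (Remark~\ref{everyfield}).

The number field can be recovered with no hypothesis on $R$.

\begin{theorem}\label{field}
Let $\Gamma\subseteq K^\times$ and $\Delta\subseteq L^\times$ be admissible, and let $\mfa\subseteq\Z[\Gamma]$ and $\mfc\subseteq\Z[\Delta]$ be non-zero ideals. If $C^*_r(\mfa\rtimes\Gamma)\cong C^*_r(\mfc\rtimes\Delta)$, then there is a field isomorphism $K\to L$ which maps $\Gamma$ onto $\Delta$.
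\end{theorem}

We do not know whether the ideal class of $\mfa$ can be recovered too. In particular, we do not settle the problem for all lattices in $\mathrm{Sol}$. The remaining ambiguity is finite, however.

\begin{theorem}\label{finite}
Let $\Gamma\subseteq K^\times$ be admissible and let $\mfa$ be a non-zero ideal of $R=\Z[\Gamma]$. Up to isomorphism, there are only finitely many discrete groups $H$ with $C^*_r(H)\cong C^*_r(\mfa\rtimes\Gamma)$. Each of them has finite index in $\mfb\rtimes\Gamma$ for some non-zero ideal $\mfb$ of $R$. If $R$ is a Dedekind domain, then $H\cong\mfb\rtimes\Gamma$ for some such $\mfb$.
\end{theorem}

We now compare this with earlier work. C*-superrigidity is known for torsion-free abelian groups \cite{Sche}, for finitely generated torsion-free $2$-step nilpotent groups \cite{Eck-Rau}, for free nilpotent groups \cite{Oml}, and for certain virtually abelian groups (see the account in \cite[\S~1.1]{C-H-S}). The non-amenable examples, such as those in \cite{Chi-Io} and \cite{A-C-F}, rest on von Neumann algebra techniques. These give no information here, because all countable amenable icc groups have the same von Neumann algebra. In the other direction, Curda, Hua and Slutsky \cite{C-H-S} have shown that many torsion-free groups are not C*-superrigid, among them all infinite free products.

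The algebras considered here have been studied before. Pooya and Valette computed the K-theory of $C^*(\BS(1,n))$ \cite{Poo-Val}. Bruce and Scarparo computed the K-theory and the primitive ideal space of $C^*(\Z[1/pq]\rtimes\Z^2)$ \cite{Bru-Sca}. For cyclic $\Gamma$, Brenken and Jorgensen \cite{Bre-Jor} and Brenken \cite{Bre} used periodic points to compare the algebras $C^*(\Z[\Gamma]\rtimes\Gamma)$ with one another. For superrigidity one must also deal with a group $H$ about which nothing is known. Like Eckhardt and Raum \cite{Eck-Rau}, we first recognize the class of groups and then identify the group within it.

Our method adapts the key idea of Li's paper \cite{Li} on semigroup C*-algebras of rings of integers. Li attaches a quotient of the C*-algebra to each prime ideal, and reads off local information from the position of a distinguished K-theory class in that quotient. The position is constrained by the Baum--Connes isomorphism for a torsion-free group. A local-global theorem then gives the number field up to arithmetic equivalence.

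For us, the quotients belong to the finite $\Gamma$-orbits in the dual group of $\mfa$. A prime $\mfp$ of $R$, for instance, contributes orbits with stabilizer $\ker(\Gamma\to(R/\mfp)^\times)$. In place of the class of the unit we use the $K_1$-classes of the elements of $H$. The Baum--Connes isomorphism fixes their position in each quotient, and this position reveals the stabilizer. It follows that every finite-dimensional irreducible representation of $H$ is induced from a character, and then that $H$ is metabelian with the same periodic point data as $\mfa\rtimes\Gamma$. Finite generation of $H$ comes from a compactness property of one ideal. Finally, the periodic point data determine the field, by a variant of Fried's theorem on cyclic resultants \cite{Fri}.

Section~\ref{pre} collects background. Section~\ref{reps} describes the finite-dimensional representations in terms of each of the two groups. In Section~\ref{K} we compare the two descriptions by means of K-theory and obtain the structure of $H$. The four theorems are proved in Section~\ref{nf}. An appendix contains two standard facts about finitely generated subrings of number fields.

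\section{Preliminaries}\label{pre}

\subsection{Group C*-algebras}

We write $u_g$ for the canonical unitaries in a group C*-algebra. For a countable group $G$, let
\[
 \mu_G\colon K_*(BG)\to K_*(C^*(G))
\]
be the assembly map from K-homology with compact supports to the K-theory of the full group C*-algebra. It is natural for arbitrary group homomorphisms \cite{Mis-Val}. If $G$ is torsion-free and amenable, then $\mu_G$ is bijective \cite{Hig-Kas}. In that case the canonical trace takes integer values on projections \cite[Proposition~6.3.1]{Val}, so that $0$ and $1$ are the only projections in $C^*(G)=C^*_r(G)$.

\begin{lemma}\label{amenable}
Let $G$ be countable, torsion-free and amenable. If $C^*_r(H)\cong C^*_r(G)$, then $H$ has the same three properties.
\end{lemma}

\begin{proof}
The algebra $C^*_r(H)$ is separable, so $H$ is countable. It has a character, so $H$ is amenable. An element $h$ of finite order $m>1$ would give the non-trivial projection $\frac1m\sum_{j=1}^m u_h^j$.
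\end{proof}

For a compact space $C$, let $H^1(C)$ be the group of homotopy classes of continuous maps $C\to\T$, written multiplicatively. If $\Lambda$ is a torsion-free abelian group, the canonical map $\Lambda\to H^1(\wh\Lambda)$ is an isomorphism (see \cite{Sche}). We treat it as an identification.

For a unital C*-algebra $A$, let $\wh A_n$ be the part of the spectrum consisting of the irreducible representations of dimension $n$. It is a Hausdorff space on which the functions $\pi\mapsto\operatorname{tr}\pi(a)$ are continuous \cite[\S~3.6]{Dix}. Hence $\pi\mapsto\det\pi(u)$ is continuous for every unitary matrix $u$ over $A$.

\begin{definition}\label{w}
For a compact subset $C\subseteq\wh A_n$, let $w_C\colon K_1(A)\to H^1(C)$ be the homomorphism which sends $[u]$ to the homotopy class of $\pi\mapsto\det\pi(u)$.
\end{definition}

\subsection{The case of $ax+b$-groups}

From now on, $\Gamma$ is a free abelian group of finite rank $k\geq1$, written multiplicatively, and all $\Gamma$-modules are countable. If $M$ is a $\Gamma$-module, then $\Gamma$ acts on the compact dual group $X=\wh M$ by $(\gamma x)(m)=x(\gamma^{-1}m)$, and
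\[
 C^*(M\rtimes\Gamma)=C(X)\rtimes\Gamma .
\]
We write $X^\Lambda$ for the subgroup of points fixed by $\Lambda\subseteq\Gamma$. A point is \emph{periodic} if its orbit is finite. We call $X$ \emph{expansive} if some neighbourhood of $0$ contains no orbit other than $\{0\}$.

The terms \emph{torsion-free} and \emph{rank} will refer to the additive group of a module, and \emph{finitely generated} to its structure over $\Z\Gamma$. If $M$ is torsion-free of finite rank, its \emph{weights} are the homomorphisms $\Gamma\to\C^\times$ which occur in a composition series of $M\otimes\C$. They are counted with multiplicity.

\begin{definition}
A $\Gamma$-module is \emph{hyperbolic} if it is finitely generated and torsion-free, has finite rank, and has no weight with image in $\T$.
\end{definition}

If $\Gamma\subseteq K^\times$ is admissible, then every non-zero ideal of $\Z[\Gamma]$ is hyperbolic. Its weights are the restrictions to $\Gamma$ of the embeddings $K\to\C$.

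\begin{lemma}\label{modules}
Let $M$ be a $\Gamma$-module with dual $X$.
\begin{enumerate}
\item[(a)] If $M$ is finitely generated, then the periodic points are dense in $X$.
\item[(b)] If $X$ is expansive, then $M$ is finitely generated, and $X^\Lambda$ is finite for every subgroup $\Lambda$ of finite index.
\item[(c)] Suppose that $M$ is finitely generated and torsion-free of finite rank. Then $X$ is expansive if and only if $M$ is hyperbolic.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $0\neq m\in M$. By Krull's intersection theorem, $m\notin\mfm^rM$ for some $r$ and some maximal ideal $\mfm$ of $\Z\Gamma$. The module $M/\mfm^rM$ is finite. So the periodic points form a subgroup of $X$ which separates the elements of $M$.

(b) Let $U$ be a neighbourhood of $0$ as in the definition. It contains the annihilator of a finite set $F\subseteq M$. The annihilator of the submodule generated by $F$ is invariant and lies in $U$, so it is trivial. Thus $F$ generates $M$. The neighbourhood $\bigcap_{\gamma}\gamma U$, with $\gamma$ running through coset representatives for $\Gamma/\Lambda$, meets $X^\Lambda$ only in $0$. So the compact group $X^\Lambda$ is discrete.

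(c) By \cite[Theorem~6.5]{Schm}, the dual of a finitely generated module is expansive if and only if no associated prime of the module has a zero in $\operatorname{Hom}(\Gamma,\T)$. In our case, the zeros of the associated primes in $\operatorname{Hom}(\Gamma,\C^\times)$ are exactly the weights.
\end{proof}

\section{Explicit description of finite-dimensional representations}\label{reps}

In this section and the next, $M$ is a torsion-free $\Gamma$-module whose dual $X$ is expansive. We put $G=M\rtimes\Gamma$ and $A=C^*(G)$. We also fix a discrete group $H$ and an identification $A=C^*_r(H)$. By Lemma~\ref{amenable}, $H$ is torsion-free and $A=C^*(H)$. So representations of $A$ can be viewed as unitary representations of $G$ and also of $H$.

We begin with $G$. Let $o\subseteq X$ be an orbit with $n<\infty$ points and stabilizer $\Lambda_o$. It gives a quotient
\[
 A_o=C(o)\rtimes\Gamma\cong M_n(C(\wh{\Lambda}_o))
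\]
of $A$. Let $C_o\subseteq\wh A_n$ be the spectrum of $A_o$. It is a $k$-torus, and it is closed in the spectrum of $A$. It contains the representation $\pi_o$ on $\ell^2(o)$ given by
\[
 \pi_o(m)\delta_x=x(m)\delta_x,\qquad \pi_o(\gamma)\delta_x=\delta_{\gamma x}.
\]
Since $o$ lies in the finite group $X^{\Lambda_o}$, the group $\pi_o(G)$ is finite. The map
\[
 t_o\colon\wh\Gamma\to C_o,\qquad z\mapsto\pi_o\otimes z,
\]
corresponds to the restriction map $\wh\Gamma\to\wh\Lambda_o$. Hence $t_o^*$ identifies $H^1(C_o)$ with the subgroup $\Lambda_o$ of $\Gamma$. We write $C_0$ and $t_0$ in the case $o=\{0\}$.

\begin{lemma}\label{Gside}
The connected components of $\wh A_n$ are the tori $C_o$ with $\#o=n$. Each of them carries a pointwise continuous family $(\rho_c)_{c\in C_o}$ of representations of $A$ on $\C^n$ such that $\rho_c$ has class $c$. The finite-dimensional representations separate the elements of $A$.
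\end{lemma}

\begin{proof}
The restriction of a finite-dimensional irreducible representation to $C(X)$ is supported on a single finite orbit. There are only finitely many orbits with $n$ points, by Lemma~\ref{modules}(b). This proves the first claim. The second follows from $A_o\cong M_n(C(\wh\Lambda_o))$. For the third, suppose that $a\in A$ vanishes in every $A_o$, and let $E\colon A\to C(X)$ be the canonical faithful expectation. Then $E(a^*a)$ vanishes at all periodic points. These are dense by Lemma~\ref{modules}, so $a=0$.
\end{proof}

We turn to $H$. Let $\Gamma'$ be the quotient of $H^{\ab}$ by its torsion subgroup. Let $p\colon H\to\Gamma'$ be the projection and $N$ its kernel. We regard characters of $\Gamma'$ as characters of $H$. For $\pi\in\wh A_n$, set
\[
 t'_\pi\colon\wh{\Gamma'}\to\wh A_n,\quad z\mapsto\pi\otimes z,
 \qquad S(\pi)=\{z\in\wh{\Gamma'}:\pi\otimes z\cong\pi\},
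\]
where the tensor products are now those of representations of $H$.

\begin{lemma}\label{Hside}
We have $\Gamma'\cong\Z^k$. For $\pi\in C_o$, the group $S(\pi)$ is finite, and $t'_\pi$ induces a homeomorphism $\wh{\Gamma'}/S(\pi)\to C_o$.
\end{lemma}

\begin{proof}
The space $\wh A_1$ is the dual group of $H^{\ab}$, and its identity component is $\wh{\Gamma'}$. By Lemma~\ref{Gside}, this component is homeomorphic to $\T^k$. So $\Gamma'=H^1(\wh{\Gamma'})\cong\Z^k$.

Let $\pi$ have dimension $n$. Taking determinants shows that $z^n=1$ for $z\in S(\pi)$, so $S(\pi)$ is finite. Thus $\wh{\Gamma'}/S(\pi)\to C_o$ is a continuous injection between $k$-tori. Its image is closed, and it is open by invariance of domain.
\end{proof}

In particular, $S_o=S(\pi)$ depends only on $o$. Let $\Lambda'_o\subseteq\Gamma'$ be its annihilator, a subgroup of index $\#S_o$. Then $(t'_\pi)^*$ identifies $H^1(C_o)$ with $\Lambda'_o$.

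\begin{lemma}\label{commutant}
Let $\pi\in C_o$. The commutant $\pi(N)'$ has a basis $(v_s)_{s\in S_o}$ of unitaries with
\begin{equation}\label{eigen}
 \pi(h)v_s\pi(h)^*=s(h)v_s\qquad(h\in H).
\end{equation}
Moreover, $\pi(N)'$ is commutative.
\end{lemma}

\begin{proof}
Conjugation gives a unitary representation of the abelian group $\Gamma'$ on the finite-dimensional space $\pi(N)'$. So this space is the direct sum of its eigenspaces. The eigenvectors for a character $s$ are the non-zero intertwiners from $\pi\otimes s$ to $\pi$. By Schur's lemma they exist exactly for $s\in S_o$, and they are then the multiples of one unitary $v_s$. This proves the first assertion.

For the second, we use the family $(\rho_c)$ from Lemma~\ref{Gside}. Realize $\pi$ on $\C^n$, and let $e\colon\R^k\to\wh{\Gamma'}$ be the universal covering homomorphism. For $r\in\R^k$, put $\pi_r=\pi\otimes e(r)$, and let $c(r)\in C_o$ be its class. Consider the closed set
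\[
 P=\{(r,W)\in\R^k\times SU(n): W\pi_rW^*=\rho_{c(r)}\}.
\]
The projection $P\to\R^k$ is proper and surjective. Its fibres are the orbits of the free action of the $n$-th roots of unity. So it is a covering, and it has a continuous section $r\mapsto W(r)$.

Let $d\in e^{-1}(S_o)$. Since $c(r+d)=c(r)$, the matrix $V=W(r)^*W(r+d)$ satisfies $V\pi_{r+d}V^*=\pi_r$, and hence $V\pi_dV^*=\pi$. Only $n$ elements of $SU(n)$ have this property. So $V=V_d$ does not depend on $r$, and $W(r+d)=W(r)V_d$ for all $r$. It follows that $V_{d+d'}=V_dV_{d'}$. Thus the $V_d$ commute with one another. As $V_d$ is a multiple of $v_{e(d)}$, so do the $v_s$.
\end{proof}

\section{K-theoretic invariants}\label{K}

We now have two descriptions of $H^1(C_o)$, as $\Lambda_o\subseteq\Gamma$ and as $\Lambda'_o\subseteq\Gamma'$. To compare them, we determine the position of the image of $K_1(A)$. With $w_C$ as in Definition~\ref{w}, set
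\[
 w_o=t_o^*\circ w_{C_o}\colon K_1(A)\to\Lambda_o\subseteq\Gamma .
\]

\begin{proposition}\label{position}
If $\#o=n$, then $w_o(\xi)=w_0(\xi)^n$ for all $\xi\in K_1(A)$.
\end{proposition}

\begin{proof}
Let $Q$ be the finite group $\pi_o(G)$. Let $\psi\colon G\to Q\times\Gamma$ be the homomorphism whose components are $\pi_o$ and the projection onto $\Gamma$, and let $j\colon\Gamma\to Q\times\Gamma$ be the inclusion. A representation $\rho$ of $Q$ of dimension $d$ gives a homomorphism
\[
 C^*(Q\times\Gamma)=C^*(Q)\otimes C(\wh\Gamma)\to M_d(C(\wh\Gamma)).
\]
Taking determinants, we obtain a map $\delta_\rho\colon K_1(C^*(Q\times\Gamma))\to H^1(\wh\Gamma)=\Gamma$. Let $\rho$ be the defining representation of $Q$ on $\ell^2(o)$, and let $1$ be the trivial one. Then
\[
 w_o=\delta_\rho\circ\psi_*,\qquad w_0=\delta_1\circ\psi_*,
\]
and $\delta_\rho(\eta)=\delta_1(\eta)^n$ for all $\eta$ in the image of $j_*$.

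As $G$ is torsion-free and amenable, $\xi$ lies in the image of $\mu_G$. By naturality, $\psi_*(\xi)$ lies in the image of $\mu_{Q\times\Gamma}$. The map $B\Gamma\to BQ\times B\Gamma$ is an isomorphism on rational homology, hence on rational K-homology. By naturality again, a non-zero multiple of $\psi_*(\xi)$ lies in the image of $j_*$. So $w_o(\xi)$ and $w_0(\xi)^n$ have a common non-zero power. Since $\Gamma$ is torsion-free, they are equal.
\end{proof}

For each finite orbit $o$, let $\theta_o$ be the composite isomorphism $\Lambda_o\cong H^1(C_o)\cong\Lambda'_o$. For $o=\{0\}$ this is an isomorphism $\theta\colon\Gamma\to\Gamma'$, because one-dimensional representations $\pi$ have $S(\pi)=\{1\}$.

\begin{corollary}\label{stabilizer}
For every finite orbit $o$, we have $\Lambda'_o=\theta(\Lambda_o)$. In particular, $\#S_o=\#o$.
\end{corollary}

\begin{proof}
Let $n=\#o$, $\pi\in C_o$ and $h\in H$. Since $\det((\pi\otimes z)(h))=z(h)^n\det\pi(h)$, we have
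\[
 \theta_o(w_o[u_h])=p(h)^n .
\]
For the orbit $\{0\}$, this says that $\gamma=w_0[u_h]$ satisfies $\theta(\gamma)=p(h)$. Proposition~\ref{position} gives $w_o[u_h]=\gamma^n$, so $\theta_o(\gamma^n)=\theta(\gamma^n)$. Every $\gamma\in\Gamma$ arises from some $h$. Hence $\theta_o$ and $\theta$ agree on a subgroup of finite index in $\Lambda_o$. As $\Gamma'$ is torsion-free, they agree on $\Lambda_o$.
\end{proof}

From now on we identify $\Gamma'$ with $\Gamma$ by means of $\theta$.

\begin{proposition}\label{abelian}
The group $N$ is abelian. For $\pi\in C_o$, the restriction $\pi|_N$ is a sum of $\#o$ distinct characters, and these form a $\Gamma$-orbit with stabilizer $\Lambda_o$. Each of them extends to a character of $p^{-1}(\Lambda_o)$ from which $\pi$ is induced.
\end{proposition}

\begin{proof}
Let $n=\#o$. By Lemma~\ref{commutant} and Corollary~\ref{stabilizer}, $\pi(N)'$ is a commutative self-adjoint subalgebra of $M_n(\C)$ of dimension $n$. So it is maximal abelian, and $\pi|_N$ is a sum of $n$ distinct characters.

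Since $\pi$ is irreducible, $H$ permutes the $n$ corresponding lines transitively. By \eqref{eigen}, the subgroup $p^{-1}(\Lambda_o)$ preserves each of them. This subgroup has index $n$, so it is the stabilizer of each line. Hence $\pi$ is induced from the character by which it acts on any one line.

In particular, $[N,N]$ acts trivially in every finite-dimensional representation of $A$. By Lemma~\ref{Gside}, $N$ is abelian.
\end{proof}

Thus $N$ is a torsion-free $\Gamma$-module. Let $Y=\wh N$, so that $C(Y)=C^*(N)\subseteq A$.

\begin{proposition}\label{expansive}
The dual $Y$ is expansive.
\end{proposition}

\begin{proof}
Let $J$ be the kernel of $C^*(H)\to C^*(H/N)$. The spectrum of $A/J$ is a component of $\wh A_1$, so it equals $C_{\{x_0\}}$ for a fixed point $x_0\in X$. Hence $J$ is the ideal generated by $C_0(X\setminus\{x_0\})$. By its definition, it is also the ideal generated by $C_0(Y\setminus\{0\})$.

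Let $U\subseteq X$ be an open neighbourhood of $0$ which contains no orbit other than $\{0\}$. Then $x_0+U$ contains no orbit other than $\{x_0\}$. Choose a continuous function $f\colon X\to[0,1]$ with $f(x_0)=0$ and $f=1$ outside $x_0+U$. Then $f\in J$. We claim that for every ideal $I$ of $A$,
\begin{equation}\label{compact}
 \|f+I\|<1\ \Longrightarrow\ J\subseteq I .
\end{equation}
Indeed, $I\cap C(X)=C_0(X\setminus Z)$ for a closed invariant set $Z$, and $\|f+I\|=\sup_Z f$. If this is less than $1$, then $Z\subseteq x_0+U$. So $Z\subseteq\{x_0\}$ and $J\subseteq I$.

For a neighbourhood $V$ of $0$ in $Y$, let $J_V$ be the ideal of $A$ generated by the functions in $C(Y)$ which vanish on $V$. These ideals form a directed family whose union is dense in $J$. So $\|f+J_V\|<1$ for some $V$, and then $J_V=J$ by \eqref{compact}.

Suppose that the orbit of $y\in Y$ lies in $V$. The restriction of $\operatorname{Ind}_N^H y$ to $C(Y)$ is a direct sum of evaluations at the points of this orbit. So $\operatorname{Ind}_N^H y$ vanishes on $J_V=J$, which forces $y=0$.
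\end{proof}

The following theorem sums up what we have learned about $H$.

\begin{theorem}\label{structure}
Let $M$ be a torsion-free $\Gamma$-module with expansive dual $X$. Let $H$ be a discrete group with $C^*_r(H)\cong C^*_r(M\rtimes\Gamma)$, and let $N\subseteq H$ be the preimage of the torsion subgroup of $H^{\ab}$. Then $N$ is torsion-free abelian, and $H/N$ can be identified with $\Gamma$ in such a way that
\begin{enumerate}
\item[(a)] the dual $Y$ of $N$ is expansive;
\item[(b)] $\#Y^\Lambda=\#X^\Lambda$ for every subgroup $\Lambda\subseteq\Gamma$ of finite index;
\item[(c)] $[H,H]=[H,N]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Only (b) and (c) remain to be shown. By Proposition~\ref{abelian}, each $\pi\in C_o$ determines a finite orbit $o'\subseteq Y$ with stabilizer $\Lambda_o$. Twisting by $\wh\Gamma$ does not change $\pi|_N$, so $o'$ depends only on $o$ by Lemma~\ref{Hside}. For (b), it is enough to show that $o\mapsto o'$ is a bijection between the finite orbits of $X$ and those of $Y$.

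Suppose that $\pi_1$ and $\pi_2$ give the same orbit in $Y$, with stabilizer $\Lambda$. Then they are induced from characters of $p^{-1}(\Lambda)$ which agree on $N$. The quotient of these characters is a character of $\Lambda$, and it extends to some $z\in\wh\Gamma$. So $\pi_1\cong\pi_2\otimes z$, and $\pi_1$ and $\pi_2$ lie in the same component. This proves injectivity.

Now let $y\in Y$ be periodic with stabilizer $\Lambda$. By (a) and Lemma~\ref{modules}(b), $Y^\Lambda$ is finite. Its annihilator $N_0$ is therefore a normal subgroup of $H$ of finite index in $N$. The group $H/N_0$ is finitely generated and has finite commutator subgroup. So its centre has finite index, and all its irreducible representations are finite-dimensional. One of them does not vanish on the minimal projection of $C^*(N/N_0)$ which corresponds to $y$. Its restriction to $N$ contains $y$. This proves surjectivity.

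In particular, Proposition~\ref{abelian} shows that every $y\in Y^\Gamma$ extends to a character of $H$. Hence $[H,H]\subseteq\bigcap_{y\in Y^\Gamma}\ker y=[H,N]$, which gives (c).
\end{proof}

\section{The number field}\label{nf}

It remains to recover the module from the numbers in Theorem~\ref{structure}(b).

\begin{proposition}\label{weights}
In the situation of Theorem~\ref{structure}, assume that $M$ is hyperbolic. Then $N$ is hyperbolic, and its weights are obtained from those of $M$ by replacing some of them by their inverses.
\end{proposition}

\begin{proof}
Lemma~\ref{count} in the appendix attaches to $M$ a finite set $\mathcal L(M)$ of non-zero homomorphisms $\Gamma\to\R$. Call $\gamma\in\Gamma$ \emph{generic} if none of them vanishes at $\gamma$. Generic elements exist, and their positive powers are generic. For generic $\gamma$, the number
\[
 F(\gamma)=\#\big(M/(\gamma-1)M\big)=\#X^{\langle\gamma\rangle}
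\]
is finite by that lemma. We claim that
\begin{equation}\label{same}
 \#\big(N/(\gamma-1)N\big)=F(\gamma).
\end{equation}
By Lemma~\ref{modules}(b), $N$ is finitely generated. So the periodic points are dense in the dual $Y^{\langle\gamma\rangle}$ of $N/(\gamma-1)N$. They form the directed union of the groups $Y^\Lambda$, where $\Lambda$ runs through the subgroups of finite index containing $\gamma$. By Theorem~\ref{structure}(b), this union has $\sup_\Lambda\#X^\Lambda=F(\gamma)$ elements. This proves \eqref{same}.

Next we show that $N$ has finite rank. Let $\mfp$ be an associated prime of $N$, and put $D=\Z\Gamma/\mfp$. This is a domain of characteristic zero. Let $\mfm$ be a maximal ideal of $D$. Since $D/\mfm$ is finite, there is a generic $\gamma$ with $\gamma-1\in\mfm$. By \eqref{same}, the support of $N/(\gamma-1)N$ consists of maximal ideals. So every prime of $D$ containing $\gamma-1$ is maximal, and $\mfm$ has height at most one by the principal ideal theorem. It follows that every non-zero prime of $D$ is maximal and has finite residue field. Hence the finitely generated $\Q$-algebra $D\otimes\Q$ is a field, and so it is a number field. As $N$ has a finite filtration by quotients of such rings $D$, its rank is finite. By Lemma~\ref{modules}(c), $N$ is hyperbolic.

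Choose $\gamma_0\in\Gamma$ at which no member of $\mathcal L(M)\cup\mathcal L(N)$ vanishes. Let $\Sigma$ be the set of $\gamma\in\Gamma$ at which each member has the same sign as at $\gamma_0$. This is a subsemigroup which generates $\Gamma$ as a group. Let $\beta_1,\dots,\beta_d$ be the weights of $M$, each replaced by its inverse if necessary so that $|\beta_i|<1$ on $\Sigma$. Define $\beta'_1,\dots,\beta'_{d'}$ in the same way for $N$. Both families are closed under complex conjugation. So Lemma~\ref{count} and \eqref{same} give
\[
 b(\gamma)\prod_{i=1}^{d}(1-\beta_i(\gamma))=F(\gamma)=b'(\gamma)\prod_{j=1}^{d'}(1-\beta'_j(\gamma))\qquad(\gamma\in\Sigma),
\]
with positive functions satisfying $b(\gamma^n)=b(\gamma)^n$ and $b'(\gamma^n)=b'(\gamma)^n$ for $n\geq1$. Both $b(\gamma)$ and $b'(\gamma)$ equal $\lim_nF(\gamma^n)^{1/n}$. Therefore
\begin{equation}\label{product}
 \prod_i(1-\beta_i)=\prod_j(1-\beta'_j)\quad\text{on }\Sigma .
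\end{equation}
No factor has a zero on $\Sigma$, so we may cancel the factors common to both sides. Suppose that some factor is left. Among the remaining characters choose $\beta$ with $|\beta(\gamma_0)|$ maximal, and expand both products. A product of two or more remaining characters has smaller modulus at $\gamma_0$, so it differs from $\beta$. Hence $\beta$ has a negative coefficient on one side of \eqref{product} and coefficient zero on the other. This contradicts the linear independence of distinct characters of the semigroup $\Sigma$. So the two families coincide.
\end{proof}

\begin{corollary}
Let $T\in GL_d(\Z)$ have no eigenvalue of modulus one, and let $H$ be a discrete group with $C^*_r(H)\cong C^*_r(\Z^d\rtimes_T\Z)$. Then $H\cong\Z^d\rtimes_{T'}\Z$, where the eigenvalues of $T'\in GL_d(\Z)$ are those of $T$ up to inverting some of them.
\end{corollary}

\begin{proof}
The module $N$ has rank $d$, and a generator of $\Gamma=\Z$ acts on it with eigenvalues which are algebraic units. By the Cayley--Hamilton theorem, $N$ is finitely generated as an abelian group. Every extension with quotient $\Z$ splits.
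\end{proof}

For the rest of this section, $\Gamma\subseteq K^\times$ is admissible, $\mfa$ is a non-zero ideal of $R=\Z[\Gamma]$, and $H$ is a discrete group with $C^*_r(H)\cong C^*_r(\mfa\rtimes\Gamma)$. By Lemma~\ref{modules}(c), the results above apply to $M=\mfa$. We write $(b,\gamma)\in K\rtimes\Gamma$ for the map $x\mapsto\gamma x+b$.

\begin{lemma}\label{embedding}
There is an embedding $H\subseteq K\rtimes\Gamma$ such that $H$ maps onto $\Gamma$ and $N=H\cap K$ is a non-zero ideal $\mfb$ of $R$.
\end{lemma}

\begin{proof}
Since $K=\Q(\Gamma)$, the weights of $\mfa$ are distinct and form a single Galois orbit with $[K:\Q]$ elements. The weights of $N$ form a Galois-stable family. By Proposition~\ref{weights}, this family has $[K:\Q]$ members and contains a weight of $\mfa$ or the inverse of one. After composing the identification $H/N\cong\Gamma$ with inversion if necessary, $N$ therefore has the same weights as $\mfa$.

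As the weights are distinct, $\Gamma$ acts diagonalizably on $N\otimes\C$. So the action of $\Q\Gamma$ on $N\otimes\Q$ factors through $K$, and $N\otimes\Q$ is one-dimensional over $K$. Being finitely generated, $N$ is isomorphic to a non-zero ideal $\mfb$ of $R$.

Let $1\neq\gamma\in\Gamma$. The element $\gamma-1$ acts invertibly on $K$. It acts as zero on $H^2(\Gamma,K)$, because $\gamma$ is central. So $H^2(\Gamma,K)=0$. Hence the extension obtained from $H$ by pushing out along $\mfb\to K$ splits, and this gives the embedding.
\end{proof}

We can now prove the results stated in the introduction.

\begin{theorem*}[Theorem~\ref{field}]
If $H=\mfc\rtimes\Delta$, with $\Delta\subseteq L^\times$ admissible and $\mfc$ a non-zero ideal of $\Z[\Delta]$, then there is a field isomorphism $K\to L$ mapping $\Gamma$ onto $\Delta$.
\end{theorem*}

\begin{proof}
The group $\mfc/[H,\mfc]$ is finite and $\Delta$ is torsion-free, so $N=\mfc$. Consider the image of $H$ in $\operatorname{End}_\Q(N\otimes\Q)$ under conjugation, together with the $\Q$-algebra which it generates. This pair is isomorphic to $(\Delta,L)$. By Lemma~\ref{embedding}, it is also isomorphic to $(\Gamma,K)$.
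\end{proof}

\begin{theorem*}[Theorem~\ref{finite}]
There are only finitely many possibilities for $H$ up to isomorphism, and $H$ has finite index in $\mfb\rtimes\Gamma$ for some non-zero ideal $\mfb$ of $R$. If $R$ is a Dedekind domain, then $H\cong\mfb\rtimes\Gamma$.
\end{theorem*}

\begin{proof}
Embed $H$ as in Lemma~\ref{embedding}. The commutator of $(b,\gamma)$ and $(b',\gamma')$ is the translation by
\begin{equation}\label{commutator}
 (\gamma-1)b'-(\gamma'-1)b .
\end{equation}
Fix $1\neq\gamma\in\Gamma$. After conjugating by a translation, we may assume that $(0,\gamma)\in H$. Then \eqref{commutator} shows that
\[
 H\subseteq(\gamma-1)^{-1}\mfb\rtimes\Gamma\cong\mfb\rtimes\Gamma,
\]
and the index is $\#(\mfb/(\gamma-1)\mfb)<\infty$. By Lemma~\ref{classes}, there are finitely many possibilities for the $R$-module $\mfb$. For each of them, the finitely generated group $\mfb\rtimes\Gamma$ has finitely many subgroups of this index.

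Now let $R$ be a Dedekind domain. Let $\gamma_1,\dots,\gamma_k$ be a basis of $\Gamma$, and let $I$ be the ideal of $R$ generated by the $\gamma_i-1$. By Theorem~\ref{structure}(c), $[H,H]=[H,N]=I\mfb$. Since $I$ is invertible, there are $r_i\in I^{-1}$ with $\sum_ir_i(\gamma_i-1)=1$. Choose $(b_i,\gamma_i)\in H$ and put $b=\sum_ir_ib_i$. For every $(b',\gamma')\in H$, formula \eqref{commutator} gives
\[
 b'-(\gamma'-1)b=\sum_ir_i\big((\gamma_i-1)b'-(\gamma'-1)b_i\big)\in I^{-1}I\mfb=\mfb .
\]
So $H$ contains the subgroup $\{((\gamma'-1)b,\gamma'):\gamma'\in\Gamma\}$, which maps isomorphically onto $\Gamma$. Hence $H\cong\mfb\rtimes\Gamma$.
\end{proof}

\begin{theorem*}[Theorems~\ref{main} and~\ref{BS}]
If $R$ is a principal ideal domain, then $R\rtimes\Gamma$ is C*-superrigid. In particular, $\BS(1,n)$ is C*-superrigid for $|n|\geq2$.
\end{theorem*}

\begin{proof}
By Theorem~\ref{finite}, $H\cong\mfb\rtimes\Gamma$, and $\mfb\cong R$ as an $R$-module. For the second statement, $\langle n\rangle\subseteq\Q^\times$ is admissible and $\Z[1/n]$ is a principal ideal domain.
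\end{proof}

\begin{remark}\label{everyfield}
Theorem~\ref{main} has examples in every number field $K$. Let $\alpha$ be an algebraic integer generating $K$. Choose an integer $q_0\geq1$ such that $\Z[\alpha,1/q_0]$ is a principal ideal domain. This is possible because $\Z[\alpha]$ has finite index in the ring of integers and the class group is finite. Let $\ell$ be a rational prime which splits completely in $K$ and divides neither $q_0$ nor the number of roots of unity in $K$. Let $\mathfrak l$ be a prime of $K$ above $\ell$.

Choose $a\in\Z$ with $\alpha+a\equiv1$ modulo $\mathfrak l$, and a multiple $q>1$ of $q_0$ with $q\equiv1$ modulo $\ell$. The group $\Gamma=\langle\alpha+a,q\rangle$ consists of elements congruent to $1$ modulo $\mathfrak l$, so it is torsion-free. It generates $K$ and contains $q$, so it is admissible. The ring $\Z[\Gamma]$ is a localization of $\Z[\alpha,1/q_0]$, so it is a principal ideal domain.
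\end{remark}

\appendix

\section{Finitely generated subrings of number fields}

The two lemmas below are well known. Formulas like the first one appear, for instance, in \cite{Mil-War}. We include short proofs in the form we need.

Let $E$ be a number field with ring of integers $\mathcal O_E$. Let $\chi\colon\Gamma\to E^\times$ be a homomorphism whose image generates $E$, and put $D=\Z[\chi(\Gamma)]$. Every non-zero ideal of $D$ contains a non-zero integer, so it has finite index. The ring $\mathcal O_ED$ is the ring $\mathcal O_{E,S}$ of $S$-integers, where $S$ is the finite set of non-archimedean places $v$ for which $|\chi|_v$ is not identically $1$. It is a finitely generated $D$-module, so it contains $D$ with finite index. We normalize absolute values so that the product formula holds.

\begin{lemma}\label{count}
Let $M$ be a hyperbolic $\Gamma$-module with weights $\chi_1,\dots,\chi_d$. There are a finite set $\mathcal L(M)$ of non-zero homomorphisms $\Gamma\to\R$, containing all the $\log|\chi_i|$, and a positive function $c$ on $\Gamma$ with $c(\gamma^n)=c(\gamma)^n$ for $n\geq1$, such that
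\[
 \#\big(M/(\gamma-1)M\big)=c(\gamma)\prod_{i=1}^d|1-\chi_i(\gamma)|
\]
whenever no member of $\mathcal L(M)$ vanishes at $\gamma$.
\end{lemma}

\begin{proof}
Choose a finite filtration of $M$ whose factors are quotients of $\Z\Gamma$ by prime ideals. Each of these primes contains an associated prime of $M$. So each factor is either finite or a ring $D=\Z[\chi(\Gamma)]$ as above. The weights of $M$ are the characters $\sigma\circ\chi$, where $D$ runs through the infinite factors and $\sigma$ through the embeddings $E\to\C$. Let $\mathcal L(M)$ consist of the $\log|\chi_i|$ and of the $\log|\chi|_v$ with $v\in S$, for all infinite factors.

Suppose that none of these vanishes at $\gamma$. The Herbrand quotient
\[
 h=\#\operatorname{coker}(\gamma-1)/\#\ker(\gamma-1)
\]
is multiplicative in short exact sequences and equals $1$ on finite modules. For an infinite factor $D$, the product formula gives
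\[
 h(D)=h(\mathcal O_{E,S})=\prod_{v\in S}|1-\chi(\gamma)|_v\prod_{\sigma\colon E\to\C}|1-\sigma\chi(\gamma)| .
\]
For $v\in S$ we have $|\chi(\gamma)|_v\neq1$, and so $|1-\chi(\gamma)|_v=\max(1,|\chi(\gamma)|_v)$. Let $c(\gamma)$ be the product of these maxima over all infinite factors and all $v$. Since $\gamma-1$ is injective on $M$, the formula follows.
\end{proof}

\begin{lemma}\label{classes}
The non-zero ideals of $D$ fall into finitely many isomorphism classes of $D$-modules.
\end{lemma}

\begin{proof}
Let $m$ be the index of $D$ in $\mathcal O_{E,S}$, and let $\mfb$ be a non-zero ideal of $D$. The class group of $\mathcal O_{E,S}$ is finite. After multiplying $\mfb$ by an element of $E^\times$, we may therefore assume that $\mfc=\mfb\,\mathcal O_{E,S}$ belongs to a fixed finite set of ideals. Then $m\mfc\subseteq\mfb\subseteq\mfc$, and $\mfc/m\mfc$ is finite.
\end{proof}

\end{document}
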